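\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cU}{\mathcal{U}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{On the minimal control time of viscous surface waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the incompressible Navier--Stokes equations in a periodic layer of depth $L$, in any dimension $n\ge2$. The fluid has viscosity $\mu$, lies below a free surface with surface tension $\sigma$, and is controlled through its velocity at the bottom. We prove that the velocity and the surface are locally exactly controllable, with small controls, in every time $T>2\mu L/\sigma$. This time is sharp for the nonlinear system: if the fluid starts with zero velocity and a small control flattens the surface earlier, the initial surface must be analytic. With large controls, small data can be brought to rest in any positive time.
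\end{abstract}

\tableofcontents

\section*{Introduction}

This paper is about the exact controllability of a viscous incompressible fluid with a free surface. The Cauchy problem near equilibrium was solved by Beale \cite{B}. We ask whether a control placed at a distance from the surface can stop both the fluid and the waves in finite time.

\paragraph{Viscous surface waves}
Let $d\ge1$, $n=d+1$ and $\T^d=(\R/2\pi\mathbb Z)^d$. Let $L,\mu,\sigma>0$ and $g\in\R$. The fluid occupies $\Omega(t)=\{(x,y)\in\T^d\times\R:\ -L<y<\eta(t,x)\}$ and satisfies, for $0<t<T$,
\[
(S_f)\quad\left\{\begin{array}{ll}
u_t+u\cdot\nabla u-\mu\Delta u+\nabla p=0,\quad \dv u=0&\text{in }\Omega(t),\\
(2\mu Du-p\,\mathrm{Id})N=(\sigma\mathcal H(\eta)-g\eta)N,\quad \eta_t=u\cdot N&\text{on }\{y=\eta\},\\
u=f&\text{on }\{y=-L\},\\
(u,\eta)|_{t=0}=(u_0,\eta_0).
\end{array}\right.
\]
Here $Du$ is the symmetric part of $\nabla u$, $N=(-\nabla_x\eta,1)$ and $\mathcal H(\eta)=\dv_x(\nabla_x\eta/|N|)$. The hydrostatic part of the pressure has been removed, and $f$ is the control. For a solution we require that $\eta>-L$, that $\eta_t$, $\nabla_x^2\eta$ and $u$ be continuous, and that $u_t,\nabla u,\nabla^2u,p,\nabla p$ be square integrable.

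We fix an integer $s>1+d/2$. An \emph{initial state} is a pair $V=(u_0,\eta_0)$ such that $\eta_0\in H^{s+1}(\T^d)$ has zero mean, $\eta_0>-L$, and $u_0\in H^s(\Omega(0))$ is divergence free and vanishes on the bottom. We set
\[
\|V\|=\|u_0\|_{H^s}+\|\eta_0\|_{H^{s+1}},\qquad
\cU=\{f\in H^1(0,T;H^{s+2}(\T^d)^n):\ f(0)=0\}.
\]
If $\|V\|+\|f\|_\cU$ is small, $(S_f)$ has exactly one small solution (Proposition \ref{cauchy}). We call it \emph{the} solution.

\medskip
In a fixed domain, the Navier--Stokes system is locally exactly controllable in any time \cite{FGIP}. Null controllability is also known when the fluid carries a rigid body \cite{BG}, and for the Stokes system coupled with a heat equation on the boundary \cite{BT}. For free boundaries, exact controllability has been proved for inviscid water waves with a pressure applied on the surface \cite{ABH}, for a one-dimensional Burgers flow \cite{GZ}, and for the planar Stefan problem with surface tension \cite{GM}.

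The works closest to $(S_f)$ are those of Court on two viscous fluids in the plane, separated by a capillary interface. He obtains feedback stabilization in the Stokes regime \cite{C1} and approximate controllability of a linear system \cite{C2}, with forces acting on the interface itself. To our knowledge, exact controllability of the free-surface Navier--Stokes equations was open in every dimension $n\ge2$, even for the linearized system.

\paragraph{Main results}
We define
\[
T_*=\frac{2\mu L}{\sigma}.
\]

\begin{theorem}\label{th1}
Let $T>T_*$. There exist $\delta>0$ and constants $C_l$ with the following property. For all initial states $V_0,V_1$ with $\|V_0\|+\|V_1\|\le\delta$, there is a control $f\in C_c^\infty((0,T)\times\T^d)^n$ satisfying
\[
\int_{\T^d}f_n(t,x)\,dx=0\quad\forall t,\qquad \|f\|_{C^l}\le C_l(\|V_0\|+\|V_1\|)\quad\forall l,
\]
such that the solution of $(S_f)$ issued from $V_0$ and the solution of $(S_0)$ issued from $V_1$ coincide at time $T$. In particular, $V_1=0$ gives $u(T)=0$ and $\eta(T)=0$.
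\end{theorem}

\begin{remark}
The time $T_*$ does not depend on $g$. Negative values of $g$ are allowed, so the theorem covers the Rayleigh--Taylor unstable case.
\end{remark}

\begin{theorem}\label{th2}
Let $T<T_*$ and $0<R<L(1-T/T_*)$. There exists $\delta>0$ with the following property. If $u_0=0$, if $\|\eta_0\|_{H^{s+1}}+\|f\|_\cU\le\delta$, and if the solution of $(S_f)$ satisfies $\eta(T)=0$, then the Fourier coefficients of $\eta_0$ satisfy
\[
\sum_{\xi\in\mathbb Z^d}e^{R|\xi|}|\eta_{0,\xi}|<\infty .
\]
Hence there are arbitrarily small smooth initial states that no control with $\|f\|_\cU\le\delta/2$ brings to rest at time $T$.
\end{theorem}

\begin{theorem}\label{th3}
For every $T>0$ there exists $\delta>0$ such that, for every initial state with $\|V\|\le\delta$, there are a continuous control $f$ and a solution of $(S_f)$ issued from $V$ with $u(T)=0$ and $\eta(T)=0$.
\end{theorem}

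\begin{remark}\leavevmode
\begin{itemize}
\item Theorem \ref{th2} assumes no bound on $f$ in terms of $\eta_0$, so it does not follow from a linearization argument.
\item The control in Theorem \ref{th3} is not small: it drains most of the layer and then refills it.
\item We do not treat the case $T=T_*$, nor controls supported in a part of the bottom.
\end{itemize}
\end{remark}

The starting point is an idea of Cornilleau and Guerrero \cite{CG}, who studied a linear advection-diffusion equation with dynamic boundary conditions in a strip. After a tangential Fourier transform, they control the mode $\xi$ at a cost $e^{C|\xi|}$ and show that it is damped by a factor $e^{-cT|\xi|}$. The two exponents have the same order in $\xi$, and the damping wins when $T$ is large.

The same competition governs $(S_f)$. A short capillary wave relaxes at the rate $\sigma|\xi|/2\mu$, as follows from the classical dispersion relation \cite[\S349]{La}, while the bottom acts on it with strength $e^{-L|\xi|}$. To get exact constants, we replace the Carleman estimate of \cite{CG} by a differential equation in $y$. To pass to the nonlinear system, we read both exponents as radii of analyticity. The free motion creates a radius $\sigma T/2\mu$, and crossing the layer uses up a radius $L$.

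Several other tools are borrowed. The change of variables is Beale's \cite{B}. Wiener norms with time-dependent exponential weights, and the integration of some modes forward and others backward in time, appear in \cite{DR}. Analyticity in time is obtained by the parameter trick of \cite{A}; qualitative analyticity of viscous capillary flows is proved in \cite{PS}. Cutting off Cauchy data with a Gevrey function and solving sideways is the method of \cite{GL}, related to the flatness approach \cite{DPRM,MRR}. Theorem \ref{th3} is an instance of Coron's return method \cite{Co}.

Section 1 studies the linear one-dimensional problem satisfied by each Fourier mode. Section 2 contains the proofs of the three theorems. A weighted estimate for the Stokes system is proved in the appendix.

Rescaling time by $\mu$ replaces $(\mu,\sigma,g)$ by $(1,\sigma/\mu^2,g/\mu^2)$. From now on, we therefore take
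\[
\mu=1,\qquad c:=\sigma/2,\qquad T_*=L/c .
\]

\noindent\textbf{Notations:}
We write $A\lesssim B$ if $A\le CB$ with $C$ independent of the frequencies and of the functions being estimated. Vectors are split as $v=(v',v_n)$. The Fourier coefficients of $U$ in $x$ are denoted by $U_\xi$, and $U|_0$ is the trace on $y=0$. We fix a smooth function $\chi(y)$ equal to $1$ for $y\ge-L/4$ and to $0$ for $y\le-L/2$.

\section{A one-dimensional Stokes problem with parameter}

In this section $\xi\in\mathbb Z^d$ is fixed, $a=|\xi|$ and $k=1+a$. The operators $\dv$, $\Delta$, $D$ are built from $\nabla=(i\xi,\partial_y)$. The interval $I$ is either the \emph{layer} $(-L,0)$ or the \emph{half-line} $(-\infty,0)$. We denote by $\|\cdot\|_I$ the norm of $L^2(I)$, and by $\|\cdot\|$ that of $L^2((0,T)\times I)$ or $L^2(0,T)$. Let $\cV$ be the space of divergence-free fields in $H^1(I)^n$, vanishing at $y=-L$ in the case of the layer. We set $\Sigma(v,q)=(2Dv-q\,\mathrm{Id})e_n|_0$ and consider
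\[
(S^\xi)\quad\left\{\begin{array}{l}
v_t-\Delta v+\nabla q=F,\qquad v(t)\in\cV,\\
\Sigma(v,q)+(g+\sigma a^2)\eta\,e_n=G,\\
\eta_t-v_n|_0=r,\\
(v,\eta)(0)=(v_0,\eta_0)\in\cV\times\mathbb C .
\end{array}\right.
\]
Solutions are taken with $v\in H^1_tL^2_y\cap L^2_tH^2_y$, $q\in L^2_tH^1_y$ and $\eta\in H^1(0,T)$. In view of Theorem \ref{th3}, we allow $g$ to be a real $C^1$ function of time.

A \emph{weight} is a function $\Phi(t,y,\xi)=\beta(y)\phi(t,\xi)$ such that:
\begin{itemize}
\item $\beta$ is smooth and nondecreasing on $(-\infty,0]$, constant for $y\le-L$, and $0\le\beta\le\beta(0)=1$;
\item $\phi\ge0$ is Lipschitz in $t$, and $\phi(t,\xi_1+\xi_2)\le\phi(t,\xi_1)+\phi(t,\xi_2)$;
\item $\phi+|\phi_t|\le M|\xi|$ and $\Phi_y\le\kappa|\xi|$, for some $M>0$ and $\kappa\in(0,1)$.
\end{itemize}
Constants may depend on $\beta,M,\kappa$, but not otherwise on $\phi$. The function $\phi$ is itself a weight, with $\beta\equiv1$, and so is $0$. We define
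\[
\|U\|_\Phi=\|e^\Phi U_t\|+\sum_{j=0}^2k^{2-j}\|e^\Phi\partial_y^jU\|,\qquad
|\eta|_\phi=k^{5/2}\|e^\phi\eta\|+k^{3/2}\|e^\phi\eta_t\|,
\]
\[
[G]_\phi=\inf\big\{\|W\|_\phi:\ W\text{ defined on }(0,T)\times(-\infty,0),\ W|_0=0,\ W_y|_0=G\big\},
\]
and we measure the data of $(S^\xi)$ by
\[
\mathcal D=\|e^\Phi F\|+[G]_\phi+k^{3/2}\|e^\phi r\|+e^{\phi(0)}\|\nabla v_0\|_I .
\]

The main result of this section says that $\eta$ relaxes at the rate $ca$. It can be estimated forward in time while the weight grows more slowly than $ca$, and backward in time while the weight grows faster.

\begin{proposition}\label{mode}
Let $0<c_-<c<c_+$. Let $\Phi$ be a weight, with $\beta\equiv1$ if $I$ is the layer.
\begin{itemize}
\item[(i)] There exists $a_0\ge1$ such that, if $a\ge a_0$ and if for some $t_0\in[0,T]$
\begin{equation}\label{slopes}
\phi_t\le c_-a\ \text{ on }(0,t_0),\qquad \phi_t\ge c_+a\ \text{ on }(t_0,T),
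\end{equation}
then every solution of $(S^\xi)$ satisfies
\begin{equation}\label{main}
\|v\|_\Phi+|\eta|_\phi\lesssim \mathcal D+k^2e^{\phi(0)}|\eta_0|\,1_{t_0>0}+k^2e^{\phi(T)}|\eta(T)|\,1_{t_0<T}.
\end{equation}
\item[(ii)] In the layer, $(S^\xi)$ has a unique solution for every $\xi$ and all data with $\mathcal D<\infty$. If $\phi_t\le c_-a$ on $(0,T)$, then \eqref{main} holds with $t_0=T$ for every $\xi$.
\end{itemize}
\end{proposition}

\subsection{Traces and weighted Stokes estimate}

\begin{lemma}\label{traces}
For both intervals and every weight, we have
\begin{gather}
\|e^\Phi U\|_{L^\infty}+\|e^\Phi(kU,U_y)\|_{L^\infty_tL^2_y\cap L^2_tL^\infty_y}+k^{3/2}\|e^\phi U|_0\|\lesssim\|U\|_\Phi,
\qquad k^2\|e^\phi\eta\|_{L^\infty}\lesssim|\eta|_\phi,\label{emb}\\
[\nabla U|_0]_\phi\lesssim\|U\|_\Phi,\label{trace}\\
k^{-1/2}\|e^\phi\partial_tv_n|_0\|\lesssim\|v\|_\Phi\qquad\text{if }\dv v=0.\label{normal}
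\end{gather}
\end{lemma}

\begin{proof}
Since $|\Phi_t|+|\Phi_y|+|\Phi_{yy}|\lesssim k$, the norms $\|U\|_\Phi$ and $\|e^\Phi U\|_0$ are uniformly equivalent. Then \eqref{emb} follows from the embedding $H^1_tL^2_y\cap L^2_tH^2_y\subset C_tH^1_y$ and from the one-dimensional inequality
\[
\sup|w|^2\lesssim k\|w\|_{L^2}^2+k^{-1}\|\partial w\|^2_{L^2},
\]
used in $t$ or in $y$. The same inequality for $w=e^\Phi\partial_tv_n$ gives \eqref{normal}, because $\partial_yv_n=-i\xi\cdot v'$.

For \eqref{trace}, we lift $U_y|_0$ by $W=2\chi e^{ky}\big(U(t,y)-U(t,y/2)\big)$, and $i\xi_jU|_0$ by $W=i\xi_jy\chi e^{ky}U$. In both cases $\|W\|_\phi\lesssim\|U\|_\Phi$, since $\phi+\kappa ky\le\Phi(y)\le\Phi(y/2)$.
\end{proof}

We shall use the following estimate, in which the stress on $y=0$ is prescribed. Its proof is given in Appendix A.

\begin{proposition}\label{stokes}
Let $\xi\ne0$. Let $\Phi$ be a weight, with $\beta\equiv1$ if $I$ is the layer. The system
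\begin{equation}\label{st}
v_t-\Delta v+\nabla q=F,\qquad v(t)\in\cV,\qquad \Sigma(v,q)=G,\qquad v(0)=v_0\in\cV
\end{equation}
has a unique solution whenever the right-hand side below is finite, and
\[
\|v\|_\Phi\lesssim\|e^\Phi F\|+[G]_\phi+e^{\phi(0)}\|\nabla v_0\|_I .
\]
\end{proposition}

\subsection{Proof of Proposition \ref{mode}}

\subsubsection{Dissipation rate}

We prove (i) by subtracting the steady Stokes flow driven by the capillary force. Let
\[
\psi_n=\chi(y)(1-ay)e^{ay},\qquad \psi'=i\xi a^{-2}\partial_y\psi_n,\qquad \pi=-2a\chi(y)e^{ay}.
\]
Then $\psi\in\cV$. For $y\ge-L/4$ we have $\psi'=-i\xi ye^{ay}$ and $\Delta\psi=\nabla\pi$. Hence
\[
\psi_n(0)=1,\qquad\Sigma(\psi,\pi)=2a\,e_n,\qquad\|\Delta\psi-\nabla\pi\|_I\lesssim1,\qquad\|\partial_y^j\psi\|_I\lesssim a^{j-1/2}\quad(j\le2).
\]
Since $2c=\sigma$, the field $w=v+ca\eta\psi$ and the pressure $q+ca\eta\pi$ solve \eqref{st} with source, stress and initial value
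\[
F+ca\eta_t\psi-ca\eta(\Delta\psi-\nabla\pi),\qquad G-g\eta\,e_n,\qquad v_0+ca\eta_0\psi .
\]
The added terms are of lower order:
\begin{itemize}
\item the added source has weighted norm $\lesssim a^{1/2}\|e^\phi\eta_t\|+a\|e^\phi\eta\|\lesssim a^{-1}|\eta|_\phi$;
\item the lifting $W=g\eta\,ye^{ay}$ gives $[g\eta]_\phi\lesssim a^{-2}|\eta|_\phi$;
\item by \eqref{emb}, $e^{\phi(0)}\|a\eta_0\nabla\psi\|_I\lesssim a^{3/2}e^{\phi(0)}|\eta_0|\lesssim a^{-1/2}|\eta|_\phi$.
\end{itemize}
Proposition \ref{stokes} therefore yields
\begin{equation}\label{w}
\|w\|_\Phi\lesssim\mathcal D+a^{-1/2}|\eta|_\phi,\qquad\text{and moreover}\qquad \|v\|_\Phi\lesssim\|w\|_\Phi+|\eta|_\phi .
\end{equation}

The equation for $\eta$ now reads $\eta_t+ca\eta=w_n|_0+r$. Thus $\zeta=e^\phi\eta$ satisfies
\[
\zeta_t+(ca-\phi_t)\zeta=Q:=e^\phi(w_n|_0+r).
\]
We multiply by $\bar\zeta$ and take the real part. By \eqref{slopes}, the coefficient $ca-\phi_t$ is at least $(c-c_-)a$ on $(0,t_0)$ and at most $-(c_+-c)a$ on $(t_0,T)$. We integrate over each interval separately. The term $|\zeta(t_0)|^2$ has a favourable sign in both identities, so
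\[
a\|\zeta\|\lesssim\|Q\|+a^{1/2}|\zeta(0)|\,1_{t_0>0}+a^{1/2}|\zeta(T)|\,1_{t_0<T}.
\]
The same bound holds for $e^\phi\eta_t=Q-ca\zeta$. By \eqref{emb} and \eqref{w}, $a^{3/2}\|Q\|\lesssim\mathcal D+a^{-1/2}|\eta|_\phi$. For large $a$ the last term is absorbed, and \eqref{main} follows.

\subsubsection{Existence and low frequencies}

We prove (ii). Only finitely many $\xi$ satisfy $a<a_0$, and for them $\phi\le Ma_0$. In view of (i), it is enough to show that $(S^\xi)$ is well posed for each fixed $\xi$, with $\phi=0$.

\begin{itemize}
\item \underline{Case $\xi\neq0$.} For $\eta\in H^1(0,T)$, let $v[\eta]$ solve \eqref{st} with stress $G-(g+\sigma a^2)\eta e_n$. We have to solve
\[
\eta(t)=\eta_0+\int_0^t\big(v[\eta]_n|_0+r\big).
\]
By \eqref{normal}, the linear part of the right-hand side is bounded from $H^1(0,T)$ to $H^2(0,T)$, hence compact on $H^1(0,T)$. By the Fredholm alternative, only uniqueness remains to be checked. For zero data, the energy identity and the bound $|v_n(t,0)|\le aL^{1/2}\|v(t)\|_I$ give
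\[
\frac d{dt}\big(\|v\|_I^2+|\eta|^2\big)\le C_\xi\big(\|v\|_I^2+|\eta|^2\big).
\]
So the solution vanishes.

\item \underline{Case $\xi=0$.} Here $v_n=0$ and $\eta_t=r$. The pressure is given by $q_y=F_n$ and $q|_0=g\eta-G_n$. If $W$ lifts $G'$, then $v'-\chi W$ solves a heat equation with an $L^2$ source, an $H^1$ initial value, a homogeneous Dirichlet condition at $-L$ and a homogeneous Neumann condition at $0$. This problem is well posed in the required class. \qed
\end{itemize}

\subsection{Cost of crossing the layer}

We now prescribe both the velocity and the stress on $y=0$ and solve downwards. Let $0<\ell\le L$. For a time frequency $\tau\in\R$, we put $m=1+|\xi|+|\tau|^{1/2}$.

\begin{lemma}\label{side}
Let $\nu>1$, $F\in L^2(-\ell,0)^n$ and $b,G\in\mathbb C^n$. The problem
\[
i\tau v-\Delta v+\nabla q=F,\quad\dv v=0\ \text{ in }(-\ell,0),\qquad v(0)=b,\quad\Sigma(v,q)=G
\]
has a unique solution. With norms taken in $L^2(-\ell,0)$, it satisfies
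\[
\sum_{j=0}^2m^{2-j}\|e^{\nu my}\partial_y^jv\|+\sum_{j=0}^1m^{1-j}\|e^{\nu my}\partial^j_yq\|\lesssim\|e^{\nu my}F\|+m^{3/2}|b|+m^{1/2}|G| .
\]
\end{lemma}

\begin{proof}
The equations can be written as
\[
\partial_yv_n=-i\xi\cdot v',\qquad v'_{yy}=(i\tau+a^2)v'+i\xi q-F',\qquad q_y=F_n-(i\tau+a^2)v_n-i\xi\cdot v'_y .
\]
So $Y=(mv,v'_y,q)\in\mathbb C^{2n}$ solves $Y_y=m\mathcal AY+(0,-F',F_n)$, where the matrix $\mathcal A(\tau,\xi)$ is uniformly bounded. The conditions on $y=0$ amount to $v(0)=b$, $v'_y(0)=G'-i\xi b_n$ and $q(0)=-2i\xi\cdot b'-G_n$. They determine $Y(0)$, and $|Y(0)|\lesssim m|b|+|G|$.

Consider a nonzero solution with $F=0$ that is proportional to $e^{\omega y}$. If $q\ne0$, then $\Delta q=0$ gives $\omega^2=a^2$. If $q=0$, then $\omega^2=a^2+i\tau$. In both cases $|\omega|\le m$, so the eigenvalues of $\mathcal A$ lie in the closed unit disc. Putting $\mathcal A$ in triangular form in an orthonormal basis, we get $|e^{\lambda\mathcal A}|\lesssim(1+|\lambda|)^{2n}e^{|\lambda|}$ for $\lambda\in\R$. Therefore
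\[
e^{\nu my}|e^{my\mathcal A}|\lesssim e^{(\nu-1)my/2}\qquad(y\le0).
\]
Duhamel's formula and Young's inequality give $m\|e^{\nu my}Y\|\lesssim m^{1/2}|Y(0)|+\|e^{\nu my}F\|$. The remaining derivatives are bounded by the equations.
\end{proof}

The next lemma will show that this construction is local in time.

\begin{lemma}\label{local}
Let $J$ be an open interval. Let $v\in H^1_tL^2_y\cap L^2_tH^2_y$ and $q\in L^2_tH^1_y$ satisfy $v_t-\Delta v+\nabla q=0$ and $\dv v=0$ in $J\times(-\ell,0)$. If $v|_0=0$ and $\Sigma(v,q)=0$ on $J$, then $v=0$ and $q=0$.
\end{lemma}

\begin{proof}
The hypotheses give $v_y|_0=0$ and $q|_0=0$. So the extension by zero is a solution in $J\times(-\ell,\infty)$. Taking the divergence gives $q_{yy}=a^2q$, whence $q=0$. Then $v$ solves a heat equation and is analytic in $y$. It vanishes for $y>0$, hence everywhere.
\end{proof}

\section{Proof of the main results}

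\subsection{Change of variables and Cauchy problem}

Let $h=E\eta$, where $(E\eta)_\xi=\chi(y)e^{|\xi|y}\eta_\xi$, and let $\Theta(x,y)=(x,y+h)$. When $\nabla h$ is small, $\Theta$ maps $\T^d\times(-L,0)$ onto $\Omega(t)$ and is the identity near the bottom. Following \cite{B}, we define $v$ and $q$ by
\[
u\circ\Theta=(1+h_y)^{-1}(\nabla\Theta)\,v,\qquad p\circ\Theta=q,
\]
where $\nabla\Theta$ is the Jacobian matrix. This is the Piola transform. The condition $\dv u=0$ becomes $\dv v=0$, and $u\cdot N=v_n|_0$ on the surface.

Each derivative $\partial$ in space or time becomes $\partial-(1+h_y)^{-1}(\partial h)\partial_y$. We multiply the momentum equation by $(\nabla\Theta)^{\mathsf T}$, which turns $\nabla p$ into $\nabla q$. We take the scalar product of the stress condition with the tangent vectors $e_j+(\partial_j\eta)e_n$ and with $N/|N|^2$. The pressure then occurs only in linear terms, and the first two lines of $(S_f)$ become
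\begin{equation}\label{flat}
\left\{\begin{array}{l}
v_t-\Delta v+\nabla q=\cF(U),\qquad\dv v=0,\\
\Sigma(v,q)+(g-\sigma\Delta_x)\eta\,e_n=\cG(U),\qquad \eta_t=v_n|_0,
\end{array}\right.
\qquad U=(v,\nabla h,h_t).
\end{equation}
We only need the form of the nonlinear terms. Schematically, they are finite sums of
\begin{equation}\label{form}
\cF:\quad P(U)\,U\,(U_t,\nabla U,\nabla^2U),\quad P(U)\,\nabla U\,\nabla U;\qquad\qquad
\cG:\quad \big(P(U)\,U\,\nabla U\big)\big|_0,
\end{equation}
where each $P$ is real analytic near $0$.

From now on $I$ is the layer, unless stated otherwise. Given a weight, we define complex Banach spaces $X^\Phi$ and $Z^\Phi$ by the norms
\[
\|U\|_{X^\Phi}=\sum_\xi\|U_\xi\|_\Phi,\qquad
\|z\|_{Z^\Phi}=\sum_\xi\big(\|v_\xi\|_\Phi+|\eta_\xi|_\phi\big),\quad\text{where }z=(v,\eta),\ \dv v=0 .
\]
For $z\in Z^\Phi$ we set $U(z)=(v,\nabla E\eta,E(v_n|_0))$, which equals $U$ when $z$ solves \eqref{flat}. We abbreviate $\cF(U(z))$ and $\cG(U(z))$ to $\cF(z)$ and $\cG(z)$.

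\begin{lemma}\label{nl}
There exists $\delta_0>0$ such that, for $z,\tilde z$ in the ball of radius $\delta_0$ of $Z^\Phi$,
\[
\sum_\xi\Big(\|e^\Phi(\cF(z)-\cF(\tilde z))_\xi\|+[(\cG(z)-\cG(\tilde z))_\xi]_\phi\Big)\lesssim\big(\|z\|_{Z^\Phi}+\|\tilde z\|_{Z^\Phi}\big)\|z-\tilde z\|_{Z^\Phi}.
\]
Moreover, $\cF$ and $\cG$ are holomorphic on this ball for the norms on the left.
\end{lemma}

\begin{proof}
We have $\|\partial_y^j(\chi e^{ay})\|_I\lesssim k^{j-1/2}$. With $\Phi\le\phi$, \eqref{emb} and \eqref{normal}, this gives $\|U(z)\|_{X^\Phi}\lesssim\|z\|_{Z^\Phi}$.

Both $\Phi$ and $k$ are subadditive in $\xi$, so products can be estimated mode by mode. By Leibniz's rule, each term in the norm of a product is of one of two types, a power of $k$ being counted as a space derivative. In the first type, one factor carries no derivative; we put it in $L^\infty$ and the other in $L^2$. In the second type, each factor carries one space derivative; we put them in $L^\infty_tL^2_y$ and $L^2_tL^\infty_y$. By \eqref{emb}, $X^\Phi$ is thus a Banach algebra. Hence $P(U)-P(0)$ is a convergent power series in $X^\Phi$ for small $U$, and the same two bounds handle the terms of $\cF$.

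For $\cG$, we use \eqref{trace} to write $\nabla U|_0=W_y|_0$, with $W|_0=0$ and $\|W\|_{X^\Phi}\lesssim\|U\|_{X^\Phi}$. For $\tilde U\in X^\Phi$ we then have $(\tilde U\nabla U)|_0=\partial_y(\tilde UW)|_0$. A second use of \eqref{trace} bounds this by $C\|\tilde U\|_{X^\Phi}\|U\|_{X^\Phi}$. So $\cF$ and $\cG$ are convergent power series with no constant or linear term, which proves the lemma.
\end{proof}

For initial data $z_0=(v_0,\eta_0)$ with $v_{0,\xi}\in\cV$ for all $\xi$, we put
\[
\|z_0\|_*=\sum_\xi\big(\|\nabla v_{0,\xi}\|_I+k^2|\eta_{0,\xi}|\big).
\]
If $z_0$ comes from a small initial state $V$, then $E\eta_0\in H^{s+1}$, and the usual product and composition rules give $\|v_0\|_{H^s}\lesssim\|V\|$. Since $s-1>d/2$, the Cauchy--Schwarz inequality yields $\|z_0\|_*\lesssim\|V\|$.

\begin{proposition}\label{cauchy}
Let $T>0$ and $g\in C^1([0,T])$. There exist $\delta_1,\delta_2>0$ such that, if $\|z_0\|_*+\|f\|_\cU\le\delta_1$, system \eqref{flat} with $z(0)=z_0$ and $v|_{y=-L}=f$ has a unique solution satisfying $\|z\|_{Z^0}\le\delta_2$. It is real if the data are real, and
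\[
\sup_t\|z(t)\|_*\lesssim\|z\|_{Z^0}\lesssim\|z_0\|_*+\|f\|_\cU .
\]
\end{proposition}

\begin{proof}
The field $v^f=(f',f_n-(y+L)\dv_xf')$ is divergence free, vanishes at $t=0$ and equals $f$ on the bottom. It satisfies $\|v^f\|_{X^0}\lesssim\|f\|_\cU$. The modes of $(v-v^f,\eta)$ have to solve $(S^\xi)$ with
\[
F=\cF(z)-v^f_t+\Delta v^f,\qquad G=\cG(z)-\Sigma(v^f,0),\qquad r=v^f_n|_0 .
\]
By Proposition \ref{mode} (ii) and Lemmas \ref{traces} and \ref{nl}, this is a fixed point problem for a contraction of a small ball of $Z^0$. Reality follows from uniqueness, and the first inequality from \eqref{emb}.
\end{proof}

By \eqref{emb}, the functions $v$, $h_t$ and $\nabla^2h$ are continuous. So $z$ gives a solution of $(S_f)$ in the sense of the introduction.

\subsection{Proof of Theorem \ref{th1}}

In this paragraph $g$ is constant. We first show that an uncontrolled solution becomes analytic, with a radius in $x$ close to $ct$.

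\begin{lemma}\label{analytic}
Let $0<c_-<c$ and $\phi=c_-t|\xi|$. There exists $\varrho\in(0,1/4)$ such that, for $f=0$ and $\|z_0\|_*$ small, the solution satisfies
\[
z(\lambda t)=\sum_{j\ge0}(\lambda-1)^jz^{(j)}(t)\qquad(1-\varrho\le\lambda\le1,\ 0\le t\le T),
\]
with $\sum_j\varrho^j\|z^{(j)}\|_{Z^\phi}\lesssim\|z_0\|_*$.
\end{lemma}

\begin{proof}
For complex $\lambda$ with $|\lambda-1|\le2\varrho$, we replace $\partial_t$ by $\lambda^{-1}\partial_t$ in \eqref{flat} and \eqref{form}, keeping $U=U(z)$. We call $\cF_\lambda$ the resulting nonlinearity. Mode by mode, the new system is $(S^\xi)$ with
\[
F=\cF_\lambda(z)+(1-\lambda^{-1})v_t,\qquad G=\cG(z),\qquad r=(1-\lambda^{-1})\eta_t .
\]
We apply Proposition \ref{mode} (ii) and Lemma \ref{nl} with the two weights $0$ and $\phi$, noting that $\phi$ vanishes at $t=0$. If $\varrho$ and $\|z_0\|_*$ are small, the associated map is a contraction of a fixed small ball, both in $Z^0$ and in $Z^\phi$, uniformly in $\lambda$. Its fixed point satisfies $\|z_\lambda\|_{Z^\phi}\lesssim\|z_0\|_*$. It is holomorphic in $\lambda$, as a uniform limit of holomorphic iterates. Let $z^{(j)}$ be its Taylor coefficients at $\lambda=1$. Cauchy's inequalities give the stated bound.

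For real $\lambda\in[1-\varrho,1]$, the function $t\mapsto z(\lambda t)$ solves the same problem and is small in $Z^0$. Hence it equals $z_\lambda$.
\end{proof}

We now connect two uncontrolled solutions. The depth $\ell$ is kept as a parameter for later use.

\begin{proposition}\label{glue}
Let $0<\ell\le L$ and $cT>\ell$. Let $z^0,z^1$ be two real solutions given by Proposition \ref{cauchy} with $f=0$, and assume that $\delta:=\|z^0(0)\|_*+\|z^1(0)\|_*$ is small enough. Then \eqref{flat} has a real solution $z$ on $(0,T)\times\T^d\times(-\ell,0)$ which equals $z^0$ near $t=0$ and $z^1$ near $t=T$. On this set, $\|z\|_{Z^0}\lesssim\delta$.
\end{proposition}

\begin{proof}
We choose $c_-\in(0,c)$, $T_1\in(0,T)$, $\nu>1$ and $R$ such that
\begin{equation}\label{balance}
\nu\ell<R<c_-T_1 .
\end{equation}
This is the only place where the hypothesis $cT>\ell$ is used.

\begin{itemize}
\item \emph{Function spaces.} For $U$ defined on $\R\times\T^d\times(-\ell,0)$, let $\hat U(\tau,\xi,y)$ be its Fourier transform in $(t,x)$. For $l=0,1,2$ we define $B^l$ by the first norm below, and for functions of $(t,x)$ we use the second:
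\[
\|U\|_{B^l}=\sum_\xi\int_\R\sum_{j=0}^lm^{l-j}\|e^{(R+\nu y)m}\partial_y^j\hat U\|_{L^2(-\ell,0)}\,d\tau,\qquad
\langle b\rangle_\gamma=\sum_\xi\int_\R m^\gamma e^{Rm}|\hat b|\,d\tau .
\]
The quantity $m^{1/2}\sup_ye^{(R+\nu y)m}|\hat U|$ is bounded by a constant times the integrand of the $B^1$ norm. In particular, $\langle U|_0\rangle_{l-1/2}\lesssim\|U\|_{B^l}$ for $l=1,2$.

The function $m$ is subadditive in $(\tau,\xi)$, and $R+\nu y>0$. By Leibniz's rule, $B^1$ and $B^2$ are therefore algebras, and the product is continuous from $B^1\times B^0$ to $B^0$. Moreover $\nabla$ maps $B^l$ to $B^{l-1}$, and $\partial_t$ maps $B^2$ to $B^0$. In view of \eqref{form}, for $U,\tilde U$ small in $B^2$,
\begin{equation}\label{nlB}
\|\cF(U)-\cF(\tilde U)\|_{B^0}+\langle\cG(U)-\cG(\tilde U)\rangle_{1/2}\lesssim\big(\|U\|_{B^2}+\|\tilde U\|_{B^2}\big)\|U-\tilde U\|_{B^2}.
\end{equation}

\item \emph{Choice of the surface motion.} By Lemma \ref{analytic}, each of the two solutions satisfies
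\[
\int_{T_1}^T\sum_{j,\xi}\varrho^je^{c_-t|\xi|}\big(\|v^{(j)}_\xi(t)\|_{H^2(I)}+|\eta^{(j)}_\xi(t)|\big)\,dt\lesssim\delta .
\]
We pick $t_*\in(T_1,T)$ at which both integrands are $\lesssim\delta$. We apply the expansion of the lemma at the time $t_*$, with $\lambda=t/t_*$. It shows that $z^0$ and $z^1$ extend holomorphically from $((1-\varrho)t_*,t_*]$ to the disc $|t-t_*|<\varrho t_*$, and that in this disc
\[
\|v^i_\xi(t)\|_{H^2(I)}+|\eta^i_\xi(t)|\lesssim\delta e^{-c_-T_1|\xi|}\qquad(i=0,1).
\]

Let $\theta_0,\theta_1$ be real functions of Gevrey class $3/2$ with disjoint compact supports in $((1-\varrho/2)t_*,t_*)$. We require that $\theta_i=1$ on a nonempty open interval $J_i$, with $J_0$ to the left of $J_1$. We take fixed functions of $t/t_*$, so that their bounds are uniform in $t_*$. We set
\[
(\bar v,\bar\eta)=\theta_0z^0+\theta_1z^1,\qquad\bar h=E\bar\eta,\qquad b=(\bar v'|_0,\bar\eta_t).
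\]
By Cauchy's inequalities, the $j$-th time derivative of $(\bar v_\xi,\bar\eta_\xi)$ is bounded in $H^2(I)\times\mathbb C$ by $C^{j+1}(j!)^{3/2}\delta e^{-c_-T_1|\xi|}$. Its Fourier transform in time is therefore bounded by $C\delta\exp(-c_-T_1|\xi|-|\tau|^{2/3}/C)$. By \eqref{balance}, it follows that $\|\bar v\|_{B^2}+\langle\bar\eta\rangle_4\lesssim\delta$. Consequently,
\begin{equation}\label{data}
\|(\bar v,\nabla\bar h,\bar h_t)\|_{B^2}+\langle b\rangle_{3/2}+\langle(g-\sigma\Delta_x)\bar\eta\rangle_{1/2}\lesssim\delta .
\end{equation}

\item \emph{Construction of the flow below this surface.} Given $v$ small in $B^2$, let $U=(v,\nabla\bar h,\bar h_t)$. Applying Lemma \ref{side} for each $(\tau,\xi)$, we obtain $(\mathcal Tv,q)\in B^2\times B^1$ such that
\[
\begin{gathered}
(\partial_t-\Delta)\mathcal Tv+\nabla q=\cF(U),\qquad\dv\mathcal Tv=0,\\
\mathcal Tv|_0=b,\qquad\Sigma(\mathcal Tv,q)=\cG(U)-(g-\sigma\Delta_x)\bar\eta\,e_n .
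\end{gathered}
\]
By \eqref{nlB} and \eqref{data}, if $C$ is large and $\delta$ is small, $\mathcal T$ is a contraction of the ball of radius $C\delta$ in $B^2$. It maps real functions to real functions.

Let $\mathcal K$ be the set of real $v$ in this ball such that $v=v^i$ for $t\in J_i$, $i=0,1$. It is closed and contains $\bar v$. Let $v\in\mathcal K$. On $J_i$ we have $\bar\eta=\eta^i$, $b=v^i|_0$ and $U=U(z^i)$. Thus each mode of $(\mathcal Tv-v^i,q-q^i)$ satisfies the hypotheses of Lemma \ref{local} on $J_i$, and vanishes there. Hence $\mathcal T\mathcal K\subset\mathcal K$, and the fixed point $v$ of $\mathcal T$ belongs to $\mathcal K$.
\end{itemize}

Since $b_n=\bar\eta_t$, the pair $(v,\bar\eta)$ solves \eqref{flat}. It coincides with $z^i$ on $J_i$, and so do the pressures. We pick $t_i\in J_i$ and define $z$ as $z^0$ on $[0,t_0]$, as $(v,\bar\eta)$ on $[t_0,t_1]$, and as $z^1$ on $[t_1,T]$. The bound on $z$ follows from $\|(v,\bar\eta)\|_{Z^0}\lesssim\|v\|_{B^2}+\langle\bar\eta\rangle_4$.
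\end{proof}

To prove Theorem \ref{th1}, we apply this construction with $\ell=L$ to the uncontrolled solutions issued from $V_0$ and $V_1$. Let $f$ be the trace on $y=-L$ of the velocity of $z$. It vanishes for $t\le\sup J_0$ and for $t\ge\inf J_1$. On $[t_0,t_1]$ it is the trace of the fixed point $v$, which satisfies
\[
\sum_\xi\int_\R e^{(R-\nu L)m}|\hat v(\tau,\xi,-L)|\,d\tau\lesssim\|V_0\|+\|V_1\|,\qquad R-\nu L>0 .
\]
So $f$ is smooth and compactly supported in time, with the stated $C^l$ bounds. By the uniqueness in Proposition \ref{cauchy}, $z$ is the solution associated with $V_0$ and $f$. It satisfies $z(T)=z^1(T)$.

Finally, $\dv v=0$ gives $\int f_n\,dx=\frac d{dt}\int\eta\,dx$ for every solution. Thus $\eta^0$ and $\eta^1$ have zero mean at all times. So does $\bar\eta$, and therefore $\int f_n\,dx=0$. \qed

\subsection{Proof of Theorem \ref{th2}}

By Proposition \ref{cauchy}, $\|z\|_{Z^0}\lesssim\delta$. We shall increase the weight step by step while keeping such a bound, until the weight is positive at $t=0$.

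Since $R+cT<L$, we can choose $c_+>c$ and $L_1$ with $L_0:=R+c_+T<L_1<L$. We put $c_-=c/2$. We fix $\beta$ and $\kappa<1$ such that $\beta=0$ for $y\le-L_1$ and $L_0\beta'\le\kappa$. We say that $\phi$ is \emph{good} if it is Lipschitz in $t$, subadditive in $\xi$, and satisfies the following conditions:
\begin{itemize}
\item $0\le\phi\le L_0|\xi|$ and $0\le\phi_t\le c_+|\xi|$;
\item for each $\xi$, \eqref{slopes} holds for some $t_0=t_0(\xi)$, and either $t_0=0$ or $\phi(0,\xi)=0$.
\end{itemize}
The corresponding functions $\Phi=\beta\phi$ are weights with the same $\beta,M,\kappa$. All constants below are therefore independent of $\phi$.

\subsubsection{A priori estimate}

Let $\phi$ be good, with $\|z\|_{Z^\Phi}\le\delta_0$. We claim that
\begin{equation}\label{apriori}
\|z\|_{Z^\Phi}\le C_1\big(\delta+\|z\|_{Z^\Phi}^2\big).
\end{equation}
Let $\chi_1(y)$ be smooth, equal to $1$ for $y\ge-L_1$ and to $0$ for $y\le-(L+L_1)/2$. For $|\xi|\ge a_0$, we define on the half-line
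\[
\tilde v_n=\chi_1v_{\xi,n},\qquad\tilde v'=\chi_1v'_\xi+i\xi|\xi|^{-2}(\partial_y\chi_1)\,v_{\xi,n},\qquad\tilde q=\chi_1q_\xi .
\]
Then $\dv\tilde v=0$, and $(\tilde v,\tilde q,\eta_\xi)$ solves $(S^\xi)$ on the half-line with $G=\cG(z)_\xi$, $r=0$ and zero initial velocity. The source equals $\cF(z)_\xi$ for $y\ge-L_1$. For $y<-L_1$ we have $\Phi=0$, and the $L^2$ norm of the source there is
\[
\lesssim\|v_\xi\|_0+\|\nabla q_\xi\|\lesssim\|v_\xi\|_0+\|\cF(z)_\xi\| .
\]
We apply \eqref{main}. Its last term vanishes because $\eta(T)=0$. The term in $\eta_0$ is present only when $\phi(0,\xi)=0$, and it is then $\lesssim|\eta_\xi|_0$ by \eqref{emb}. Since $\tilde v=v_\xi$ wherever $\Phi\ne0$, we obtain
\[
\|v_\xi\|_\Phi+|\eta_\xi|_\phi\lesssim\|v_\xi\|_0+|\eta_\xi|_0+\|e^\Phi\cF(z)_\xi\|+[\cG(z)_\xi]_\phi .
\]
This also holds for $|\xi|<a_0$, since the weight is then bounded. Summing over $\xi$ and using Lemma \ref{nl} gives \eqref{apriori}.

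\subsubsection{Increase of the weight}

We enlarge $C_1$ so that $\|z\|_{Z^0}\le2C_1\delta$, and we take $\delta$ such that $3C_1\delta\le\delta_0$ and $9C_1^2\delta\le1$. We say that $\phi$ is \emph{reached} if $\|z\|_{Z^{\beta\phi}}\le2C_1\delta$. By \eqref{apriori}, a good $\phi$ is reached as soon as $\|z\|_{Z^{\beta\phi}}\le3C_1\delta$.

Let $(\phi_K)_{K\ge0}$ be a nondecreasing family of good functions such that $|\phi_K-\phi_{K'}|\le C|K-K'|$ uniformly in $(t,\xi)$. Assume that $\phi_0$ is reached. Then $K\mapsto\|z\|_{Z^{\beta\phi_K}}$ is finite and continuous, and takes no value in $(2C_1\delta,3C_1\delta]$. So every $\phi_K$ is reached. By monotone convergence, $\lim_{K\to\infty}\phi_K$ is reached too. We apply this argument to three families.

\begin{itemize}
\item The functions $\phi_K=c_-t\min(|\xi|,K)$ are good, with $t_0=T$, and $\phi_0=0$. So $c_-t|\xi|$ is reached.

\item For $\gamma>0$ let $\phi^\gamma=\max(c_-t,\,c_+t-\gamma)|\xi|$. By the first step, $\phi^\gamma$ is reached for $\gamma=(c_+-c_-)T$. Assume that $\phi^\gamma$ is reached, set $\gamma'=(1-c_-/c_+)\gamma$, and consider
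\[
\phi_K=\max\Big\{c_-t|\xi|,\ (c_+t-\gamma)|\xi|+(\gamma-\gamma')\min(|\xi|,K)\Big\}.
\]
If $c_+t\ge\gamma$, both entries are subadditive in $\xi$, and so is their maximum. If $c_+t\le\gamma$, the second entry is at most $(c_+t-\gamma')|\xi|\le c_-t|\xi|$, so that $\phi_K=c_-t|\xi|$. Thus $\phi_K$ is subadditive for all $t$, and vanishes at $t=0$. For fixed $\xi$ it is the maximum of two affine functions of $t$, with slopes $c_-|\xi|$ and $c_+|\xi|$, so \eqref{slopes} holds.

Hence $\phi_K$ is good, and its limit $\phi^{\gamma'}$ is reached. Repeating this step sends $\gamma$ to $0$. By monotone convergence, $c_+t|\xi|$ is reached.

\item The functions $\phi_K=c_+t|\xi|+R\min(|\xi|,K)$ are good, with $t_0=0$. So $(R+c_+t)|\xi|$ is reached.
\end{itemize}

The last inequality of \eqref{emb}, used at $t=0$, now gives $\sum_\xi e^{R|\xi|}|\eta_{0,\xi}|\lesssim\delta$. In particular $\eta_0$ is analytic. For the last assertion of the theorem, it suffices to take for $\eta_0$ a small multiple of a smooth, non-analytic function with zero mean. \qed

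\subsection{Proof of Theorem \ref{th3}}

We choose $\ell\in(0,L]$ with $\ell<cT/3$. Let $\alpha\in C_c^\infty(0,T)$ satisfy $0\le\alpha\le L-\ell/2$, and $\alpha=L-\ell/2$ on $[T/3,2T/3]$. We build in three pieces a solution of \eqref{flat} in which $g$ is replaced by $g-\alpha''(t)$.
\begin{itemize}
\item On $[0,T/3]$, we take the uncontrolled solution issued from $V$, given by Proposition \ref{cauchy}. It satisfies $\|z(T/3)\|_*\lesssim\|V\|$.
\item On $[T/3,2T/3]$ we have $\alpha''=0$. Proposition \ref{glue} with $z^1=0$ joins $z(T/3)$ to $0$ in the layer of depth $\ell$.
\item On $[2T/3,T]$ we take the zero solution.
\end{itemize}
If $\|V\|$ is small, then $|h|<\ell/2$. In the physical variables, we thus obtain $(u,p,\eta)$ defined at least for $\alpha(t)-L\le y\le\eta(t,x)$, with $\eta>\alpha-L$. We translate this solution vertically by setting
\[
\eta^\sharp=\eta-\alpha,\qquad u^\sharp=u(t,x,y+\alpha)-\alpha'e_n,\qquad p^\sharp=p(t,x,y+\alpha)+(y+\alpha)\alpha''-g\alpha .
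\]
These functions are defined for $-L\le y\le\eta^\sharp$. The translation adds $-\alpha''e_n$ to the material derivative of the velocity, and the added pressure gradient cancels this term. On the surface, $\eta^\sharp_t=u\cdot N-\alpha'=u^\sharp\cdot N$ and
\[
(2Du^\sharp-p^\sharp\,\mathrm{Id})N=\big(\sigma\mathcal H(\eta)-(g-\alpha'')\eta-\alpha''\eta+g\alpha\big)N=\big(\sigma\mathcal H(\eta^\sharp)-g\eta^\sharp\big)N .
\]
So $(u^\sharp,p^\sharp,\eta^\sharp)$ solves $(S_f)$ with the continuous control $f=u^\sharp|_{y=-L}$. Since $\alpha$ vanishes near $0$ and $T$, this solution starts from $V$ and is at rest at time $T$. \qed

\appendix
\section{Proof of Proposition \ref{stokes}}

Without weight, this is a classical maximal regularity estimate (compare \cite{B}). We give a full proof in order to follow the dependence on $\xi$. We recall that $a\ge1$.

We use Korn's inequality $\|\nabla v\|_I\lesssim\|Dv\|_I$ on $\cV$. On the half-line, its constant is independent of $\xi$ by rotation and scaling. The case of the layer follows by extension by zero. Uniqueness for \eqref{st} follows from the energy identity.

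\begin{itemize}
\item \emph{Resolvent estimate.} Let $\tau\in\R$ and $m=1+a+|\tau|^{1/2}$. Let $G\in\mathbb C^n$, and let $F\in L^2(I)^n$ be divergence free. The Lax--Milgram lemma gives $v\in\cV$ such that
\[
\int_I\big(i\tau v\cdot\bar w+2Dv:\overline{Dw}\big)=\int_IF\cdot\bar w+G\cdot\bar w(0)\qquad\forall w\in\cV .
\]
We take $w=v$ and use $m|v(0)|^2\lesssim m^2\|v\|_I^2+\|v_y\|_I^2$. This gives
\[
m^2\|v\|_I+m\|v_y\|_I\lesssim\Lambda:=\|F\|_I+m^{1/2}|G| .
\]
By de Rham's theorem there is $q$ with $i\tau v-\Delta v+\nabla q=F$. Since $\partial_y^2v_n=-i\xi\cdot v'_y$, the last component of this equation gives $\|q_y\|_I\lesssim\Lambda$.

Moreover $\Delta q=0$. So $q$ is a multiple of $e^{ay}$ on the half-line, and a combination of $e^{ay}$ and $e^{-ay}$ in the layer. In $L^2(-L,0)$, the cosine of the angle between these two functions is $aL/\sinh(aL)\le L/\sinh L<1$. In both cases, $a\|q\|_I\lesssim\|q_y\|_I$. The other components of the equation then bound $v'_{yy}$, and we get
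\begin{equation}\label{res}
\sum_{j=0}^2m^{2-j}\|\partial_y^jv\|_I+\|\nabla q\|_I\lesssim\|F\|_I+m^{1/2}|G| .
\end{equation}
As $w(0)$ is arbitrary, an integration by parts shows that $\Sigma(v,q)=G$.

\item \emph{The case $\Phi=0$.} For each $t$, let $q^1(t)\in H_0^1(I)$ solve $\Delta q^1=\dv F$. Subtracting $q^1$ from the pressure does not change $\Sigma$. We may therefore assume that $\dv F=0$.

Suppose first that $v_0=0$. Let $W$ be a lifting of $G$ with $\|W\|_0\le2[G]_0$. Let $W^\flat$ solve $W^\flat_t=\Delta W^\flat$ on the half-line, with $W^\flat_y|_0=0$ and the same initial value as $W$. By \eqref{emb}, $\|W^\flat\|_0\lesssim\|W\|_0$. The function $\tilde W=W-W^\flat$ vanishes at $t=0$ and satisfies $\tilde W_y|_0=G$. We extend it evenly about $t=T$, and by zero outside $(0,2T)$. This extends $G$ to $\R$, and the Fourier transforms in time satisfy
\[
m^{1/2}|\hat G(\tau)|\lesssim m^2\|\hat{\tilde W}(\tau)\|_{L^2}+\|\partial_y^2\hat{\tilde W}(\tau)\|_{L^2}.
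\]
We extend $F$ by zero. Then \eqref{res} and Plancherel's theorem give a solution on $\R\times I$ with $\|v\|_0\lesssim\|F\|+[G]_0$. For $t<0$ the function $\|v(t)\|_I$ is nonincreasing and square integrable, so it vanishes.

Suppose now that $F=0$ and $G=0$. The form $2\int_IDv:\overline{Dw}$ defines a positive self-adjoint operator on the closure of $\cV$ in $L^2$, with form domain $\cV$. The spectral theorem gives a solution with $\|v_t\|\lesssim\|\nabla v_0\|_I$. We conclude by applying \eqref{res} at almost every time, with $\tau=0$ and source $-v_t$.

\item \emph{The case $\Phi=\phi$.} For bounded $a$ the weight is bounded, so from now on we may assume that $a$ is large. The field $e^\phi v$ solves \eqref{st} with data $e^\phi F+\phi_te^\phi v$, $e^\phi G$ and $e^{\phi(0)}v_0$. We apply the previous case and absorb the term $\|\phi_te^\phi v\|\le Ma^{-1}\|v\|_\phi$.

\item \emph{A general weight on the half-line.} We use Agmon's method on two scalar equations. First we test the equation of $q^1$ against $e^{2\Phi}q^1$, which gives
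\[
\|(e^\Phi q^1)_y\|_I^2+\int_I(a^2-\Phi_y^2)|e^\Phi q^1|^2\lesssim\|e^\Phi F\|_I\big(\|(e^\Phi q^1)_y\|_I+a\|e^\Phi q^1\|_I\big).
\]
Since $\kappa<1$, the field $F^1=F-\nabla q^1$ satisfies $\|e^\Phi F^1\|\lesssim\|e^\Phi F\|$. We extend its tangential components as odd functions of $y$, and we extend $F^1_n$ and $\Phi$ as even functions. The extension of $F^1$ is divergence free on $\R$. Hence so is the solution $v^1$ of
\[
v^1_t-v^1_{yy}+a^2v^1=F^1\ \text{ in }(0,T)\times\R,\qquad v^1|_{t=0}=0 .
\]
Testing against $e^{2\Phi}v^1$ gives
\[
\frac12\frac d{dt}\int_\R|e^\Phi v^1|^2+\int_\R|(e^\Phi v^1)_y|^2+\int_\R(a^2-\Phi_y^2-\Phi_t)|e^\Phi v^1|^2=\operatorname{Re}\int_\R e^{2\Phi}F^1\cdot\bar v^1 .
\]
For large $a$ we have $a^2-\Phi_y^2-\Phi_t\ge(1-\kappa^2)a^2/2$. Therefore $a^2\|e^\Phi v^1\|+a\|e^\Phi v^1_y\|\lesssim\|e^\Phi F\|$, with norms on $(0,T)\times\R$ on the left. Testing next against $e^{2\Phi}v^1_t$, we find
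\[
\|e^\Phi v^1_t\|^2\lesssim\big(\|e^\Phi F^1\|+a^2\|e^\Phi v^1\|+a\|e^\Phi v^1_y\|\big)\|e^\Phi v^1_t\|+a\|e^\Phi v^1_y\|^2 .
\]
The equation then bounds $v^1_{yy}$, so that $\|v^1\|_\Phi\lesssim\|e^\Phi F\|$.

Finally, since $q^1|_0=0$, the pair $(v-v^1,q-q^1)$ solves \eqref{st} with zero source, initial value $v_0$ and stress $G-\Sigma(v^1,0)$. By \eqref{trace}, $[\Sigma(v^1,0)]_\phi\lesssim\|v^1\|_\Phi$. The case $\Phi=\phi$ now gives the required bound for $\|v-v^1\|_\phi$, which dominates $\|v-v^1\|_\Phi$. \qed
\end{itemize}

\end{document}
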